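\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cn}[1]{\|#1\|_{\mathcal C}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Fill-ins and the Cauchy transform]{Fill-ins with nonnegative scalar curvature and the Cauchy transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

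\begin{abstract}
We determine, up to a constant factor depending only on the boundary metric, which positive functions $H$ on a surface occur as the mean curvature of a compact $3$-manifold of nonnegative scalar curvature. The criterion is a bound for the Cauchy transform on $L^2(H\,dA)$. For Bartnik data it gives a converse to the spinorial obstruction of Hijazi and Montiel. We also show that the amount of mean curvature which can concentrate on a compact set is comparable to the analytic capacity of that set.
\end{abstract}

\maketitle

\section{Introduction}

A quasi-local mass measures the energy of a time-symmetric region in terms of the metric $\gamma$ and the mean curvature $H$ of its boundary. The dominant energy condition makes the scalar curvature of the region nonnegative, so one would like to know which pairs $(\gamma,H)$ can occur. This question grew out of Bartnik's work \cite{Bartnik}. It was studied by Jauregui \cite{J} and by Jauregui, Miao and Tam \cite{JMT}, and it is part of Problem~A in Gromov's list \cite{Gromov}.

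Throughout, $(\Sigma,\gamma)$ is a closed, connected, oriented surface. Metrics and mean curvatures are smooth, and the unit sphere in $\R^3$ has $H=2$.

\begin{definition}
A \emph{fill-in} of $(\Sigma,\gamma,H)$ is a compact $3$-manifold of nonnegative scalar curvature having $(\Sigma,\gamma)$ as a boundary component with mean curvature $H$, all other boundary components being minimal. For $H>0$, put
$$\lambda_0(\gamma,H)=\sup\{\lambda>0\mid (\Sigma,\gamma,\lambda H)\text{ has a fill-in}\}.$$
The triple is called \emph{Bartnik data} if $\gamma$ has positive Gaussian curvature and $H>0$.
\end{definition}

Many obstructions to fill-ins are known. For Bartnik data, Shi and Tam \cite{ShiTam} bound $\int H$ by the total mean curvature of the Euclidean embedding. It was shown in \cite{JMT} that this condition is not sufficient. Bounds on $\int H$ for general boundary metrics were obtained in \cite{MM,SWW}, and recently in \cite{Bar,FHH,WW}. Spinors give an obstruction that also sees how $H$ is distributed. Write $\lambda_1(H^2\gamma)$ for the least positive Dirac eigenvalue of the metric $H^2\gamma$.

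\begin{thm}[Hijazi--Montiel \cite{HM}]\label{thm-HM}
If Bartnik data $(\Sigma,\gamma,H)$ have a fill-in, then $\lambda_1(H^2\gamma)\ge\frac12$.
\end{thm}

Much less is known about existence. The constructions in \cite{J,SWWZ} apply when $H$ is small pointwise, and there is a wide gap between this and the obstructions above. In this paper we close the gap up to a constant factor.

\begin{definition}
The \emph{Cauchy norm} $\cn\mu$ of a positive measure $\mu$ on $\C$ without atoms is the supremum over $\delta>0$ of the norms on $L^2(\mu)$ of the operators
$$f\mapsto\int_{|x-y|>\delta}\frac{f(y)}{x-y}\,d\mu(y).$$
On $\Sigma$, fix finitely many holomorphic charts onto the disc $\mathbb D_4=\{|x|<4\}$ such that the discs $\mathbb D_1$ cover $\Sigma$. For $H\ge0$, let $\mu_i$ be the restriction of $H\,dA$ to the $i$-th disc $\mathbb D_2$, and put $\cn H=\max_i\cn{\mu_i}$.
\end{definition}

Another choice of charts changes $\cn H$ by a bounded factor.

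\begin{thm}\label{thm-main}
Suppose that $(\Sigma,\gamma)$ has at least one fill-in with positive mean curvature. There are constants $c,C>0$, depending only on $\gamma$ and the charts, such that for every $H>0$:
\begin{enumerate}
\item[(i)] if $\cn H\le c$, then $(\Sigma,\gamma,H)$ has a fill-in;
\item[(ii)] if $(\Sigma,\gamma,H)$ has a fill-in, then $\cn H\le C$.
\end{enumerate}
In particular, $c\le\lambda_0(\gamma,H)\,\cn H\le C$.
\end{thm}

The hypothesis holds whenever $\gamma$ has positive curvature, by the Weyl embedding theorem. The criterion can be made explicit. Let $\mathfrak c(x,y,y')$ be the inverse radius of the circle through three points. By fact (B) in Section \ref{sec-norm}, $\lambda_0^{-2}$ is comparable to
$$\max_i\ \sup_{B=B(x_0,r)}\left[\frac{\mu_i(B)^2}{r^2}+\frac1{\mu_i(B)}\iiint_{B^3}\mathfrak c^2\,d\mu_i\,d\mu_i\,d\mu_i\right].$$
Theorem \ref{thm-main} also yields a converse to Theorem \ref{thm-HM}.

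\begin{thm}\label{thm-dirac}
For all Bartnik data,
$$c(\gamma)\,\lambda_1(H^2\gamma)\le\lambda_0(\gamma,H)\le2\lambda_1(H^2\gamma),$$
where $c(\gamma)>0$ does not depend on $H$.
\end{thm}

Next we localize the problem of bounding the total mean curvature. For a compact set $E\subset\Sigma$, put
$$\mathfrak m(E)=\inf_{U\supset E\text{ open}}\ \sup\Big\{\int_UH\,dA\ \Big|\ H>0,\ (\Sigma,\gamma,H)\text{ has a fill-in}\Big\}.$$

\begin{thm}\label{thm-capacity}
Let $\gamma$ be as in Theorem \ref{thm-main}. For compact subsets $E$ of a coordinate disc $\mathbb D_1$, the number $\mathfrak m(E)$ is comparable to the analytic capacity of $E$, with constants independent of $E$. In particular, $\mathfrak m(E)=0$ if and only if $E$ is removable for bounded holomorphic functions.
\end{thm}

The main work is the following deformation result. Since only $\cn\mu$ is assumed small, $\mu$ may be arbitrarily large in every $L^p$ norm with $p>1$.

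\begin{thm}\label{thm-deform}
Let $(\Omega,g)$ be a compact $3$-manifold of positive scalar curvature, and let $(\Sigma,\gamma)$ be a boundary component with mean curvature $H_g$. Given $\delta>0$, there is $\e_1>0$ with the following property. For every smooth $\mu\ge0$ with $\cn\mu\le\e_1$, there is a metric $g'$ of positive scalar curvature which induces $\gamma$ on $\Sigma$, has mean curvature $H_g-\delta+\mu$, satisfies $|g'-g|<\delta$, and equals $g$ outside the $\delta$-neighborhood of $\Sigma$.
\end{thm}

The idea is as follows. The spinor representation of surfaces \cite{Friedrich,KPP} realizes the desired mean curvature on a surface in $\R^3$, but only after a conformal change of $\gamma$. Undoing this change in a collar creates scalar curvature which is a divergence plus a quadratic term. We remove the divergence with the conic operator of Mao and Tao \cite{MaoTao}. The quadratic term has to be paid for with boundary mean curvature, and the key point is that this cost has much smaller Cauchy norm than the mean curvature we began with. A fixed point argument then absorbs it.

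Section \ref{sec-norm} contains the harmonic analysis, which rests on theorems of Tolsa. In Section \ref{sec-flat} we construct collars of a flat boundary, and in Section \ref{sec-deform} we prove Theorem \ref{thm-deform}. The remaining theorems are proved in Section \ref{sec-apps}. Our constants are not sharp, and we do not decide whether the supremum defining $\lambda_0$ is attained, as conjectured in \cite{J}.

\section{Analysis of the Cauchy norm}\label{sec-norm}

In this section and the next, implicit constants are absolute unless stated otherwise. We write $CB$ and $CQ$ for dilates of a disc or square by an absolute constant, $\ell(Q)$ for side length, and $\avg$ for a mean value. A function $V\ge0$ is identified with the measure $V\,dx$. Put
$$\Theta(\mu)=\sup_{x,r}\frac{\mu(B(x,r))}r,\qquad U_{\sigma,\tau}(x)=\iint\mathfrak c(x,y,y')^2\,d\sigma(y)\,d\tau(y'),$$
and $\mathfrak c^2(\mu)=\int U_{\mu,\mu}\,d\mu$. The centered maximal operator $\mathcal M_\mu$ of any measure $\mu$ is of weak type $(1,1)$ and bounded on $L^p(\mu)$ for $p>1$.

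We use four known facts. Their constants depend only on the constants in the hypotheses, so by homogeneity they take the following form.

\begin{enumerate}
\item[(A)] The Cauchy norm is homogeneous and monotone, $\Theta(\mu)\lesssim\cn\mu$, and $\cn{\mu+\sigma}\lesssim\cn\mu+\cn\sigma$ \cite[Chapter 2]{Tbook}.
\item[(B)] For any fixed $C\ge1$, $\cn\mu^2\approx\Theta(\mu)^2+\sup_B\mathfrak c^2(\mu|_B)/\mu(CB)$ \cite[Chapter 3]{Tbook}.
\item[(C)] If $K$ is odd and $|\nabla^jK(x)|\le|x|^{-1-j}$ for $j\le2$, then the truncations of $f\mapsto K*(f\mu)$ have norm at most $C_p\cn\mu$ on $L^p(\mu)$, for $1<p<\infty$. The maximal truncation is of weak type $(1,1)$ with constant $\lesssim\cn\mu$. See \cite{Todd,GS} for $L^2$, and \cite{NTV} for the rest.
\item[(D)] For every square $Q$ \cite{Tmem},
$$\int_Q\int_0^\infty\Big|\frac{\mu(Q\cap B(x,r))}r-\frac{\mu(Q\cap B(x,2r))}{2r}\Big|^2\frac{dr}r\,d\mu(x)\lesssim\cn\mu^2\mu(Q).$$
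\end{enumerate}

For a bounded, compactly supported density, $\cn V$ is comparable to the norm of the untruncated operator. Indeed, as in \cite{LT}, multiplying a kernel by $m((x-y)/\delta)$, with $m\in C_c^\infty$, increases its norm by at most a factor $C\|\hat m\|_{L^1}$. Taking $m(x)$ to be $x$ times a bump function bounds $\Theta(V)$. Taking $m=1$ near $0$ then bounds the truncations.

Say that $a\ge0$ on $\C\times(0,\infty)$ is \emph{Carleson for $\mu$ with constant $A$} if
$$\int_Q\int_0^{\ell(Q)}a(y,t)\,\frac{dt}t\,d\mu(y)\le A\,\mu(CQ)\quad\text{for all squares }Q.$$
Let $P_t(x)=t^{1/2}(t+|x|)^{-5/2}$.

\begin{lemma}\label{lem-bal}
If $a$ is Carleson for $\mu$ with constant $A$, then
$$\nu(x)=\iint P_t(x-y)\,a(y,t)\,d\mu(y)\frac{dt}t\quad\text{satisfies}\quad\cn\nu\lesssim A\cn\mu.$$
\end{lemma}

\begin{proof}
Assume $A=\cn\mu=1$. We have $P_t\lesssim\sum_{j\ge0}2^{-j/2}(2^jt)^{-2}1_{B(0,2^jt)}$, and $\sum_j2^{-j/2}a(y,2^{-j}t)$ is again Carleson. So we may replace $P_t$ by $t^{-2}1_{B(0,t)}$.

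Let $B$ have radius $r$, and split $\nu=\nu_1+\nu_2$ according as $t\le r$ or $t>r$. On $B$ we have $\nu_2\lesssim1/r$, by the Carleson condition and (A). We also have $\nu_2\lesssim r^{-2}\nu(3B)$ there, because a disc of radius $t>r$ that meets $B$ covers a fixed fraction of $3B$.

Let $F\ge0$, and let $F^*$ be its uncentered Lebesgue maximal function. If $y\in2B$, $t\le r$ and $\avg_{B(y,t)}F>s$, then a large dilate of $B(y,t)$ lies in $U=\{x\in CB: F^*>cs\}$. Hence $t\le\ell(Q_j)$ for the Whitney square $Q_j$ of $U$ containing $y$. We choose these squares so that their dilates in the Carleson condition lie in $U$ and have bounded overlap. Summing over $j$ and integrating in $s$ gives $\int_BF\,d\nu_1\lesssim\int_{CB}F^*d\mu$. It follows that $\Theta(\nu)\lesssim1$ and
\be\label{eq-emb}
\int_BF\,d\nu\lesssim\int_{CB}F^*\,d\mu+\nu(3B)\avg_BF.
\ee

Now let $F=U_{\sigma,\tau}$ with $\Theta(\sigma),\Theta(\tau)\lesssim1$. We claim that $F^*\lesssim F+1$. Let $x'\in B(x,t)$. If $y,y'\notin B(x,2t)$, the formula
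$$\mathfrak c(x,y,y')=\frac{2\dist(x,\text{line through }y,y')}{|x-y||x-y'|}$$
gives $\mathfrak c(x',y,y')\lesssim\mathfrak c(x,y,y')+t|x-y|^{-1}|x-y'|^{-1}$. These pairs contribute $\lesssim F(x)+1$ to $F(x')$. For the other pairs we use $\int\mathfrak c(x',y,y')^2d\tau(y')\lesssim|x'-y|^{-1}$. After integration over $y\in B(x,2t)$ and averaging in $x'$, they contribute $\lesssim1$. This proves the claim. The same estimate shows that $\avg_BF\lesssim1$ if $\sigma,\tau$ are supported in $CB$.

With $\bar\mu=\mu+\nu$, \eqref{eq-emb} therefore gives, for such $\sigma,\tau$,
$$\int_BU_{\sigma,\tau}\,d\bar\mu\lesssim\int_{CB}U_{\sigma,\tau}\,d\mu+\bar\mu(CB).$$
Applying this in each of the three variables, we get $\mathfrak c^2(\bar\mu|_B)\lesssim\mathfrak c^2(\mu|_{CB})+\bar\mu(CB)\lesssim\bar\mu(CB)$. The lemma follows from (B).
\end{proof}

We also need a form of the John--Nirenberg inequality. For a function $F(x,t)$, continuous in $x$, put $F_Q(x)=\sup_{t\le\ell(Q)}|F(x,t)-F(x,\ell(Q))|$.

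\begin{lemma}\label{lem-JN}
Given $C_0$, there is $\kappa>0$ with the following property. Suppose that $|F(x,t)-F(x',t')|\le A$ whenever $|x-x'|\le t$ and $t/2\le t'\le2t$. Suppose also that $\mu\{x\in Q:F_Q>A\}\le\kappa\mu(C_0Q)$ for all $Q$. Then $\int_Qe^{cF_Q/A}d\mu\lesssim\mu(2Q)$, where $c=c(C_0)>0$.
\end{lemma}

\begin{proof}
Fix $Q$ and a large multiple $A'$ of $A$. For $k\ge1$, let $U_k$ be the set of interior points of $(1+2^{-k})Q$ where $F_Q>kA'$. Take Whitney squares $Q_j$ of $U_k$ such that the $C_0Q_j$ lie in $U_k$ and have bounded overlap.

Let $x\in Q_j\cap U_{k+1}$. Either $F_Q\le kA'$ at a point within $C\ell(Q_j)$ of $x$, or $\ell(Q_j)\gtrsim2^{-k}\ell(Q)$. In both cases $|F(x,t)-F(x,\ell(Q))|\le kA'+CA$ for $\ell(Q_j)\le t\le\ell(Q)$. Hence $F_{Q_j}(x)>A$. Thus $\mu(U_{k+1})\le C\kappa\mu(U_k)\le\frac12\mu(U_k)$.
\end{proof}

Next we measure the distance from an $\R^3$-valued measure $M$ to the \emph{flat measures} $\Pi=c\,\mathcal H^1|_\Gamma$, where $c\in\R^3$ and $\Gamma$ is a line. Put
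\begin{gather*}
\|M\|_{x,t}=\sup\Big\{\frac1t\Big|\int\varphi\Big(\frac{y-x}t\Big)dM(y)\Big|:\ \varphi\in C^5_c(B(0,1)),\ \|\varphi\|_{C^5}\le1\Big\},\\
\alpha(x,t)=\min\{\|M-\Pi\|_{x,t}:\ \Pi\text{ flat},\ x\in\Gamma\}.
\end{gather*}
This is a variant of Tolsa's $\alpha$-numbers \cite{Talpha}. Note that $\alpha(x,t)\lesssim\alpha(x,t')$ for $t\le t'\le2t$.

\begin{prop}\label{prop-alpha}
Let $V$ be a bounded, compactly supported density with $\cn V\le\e$. Let $M=fV$, where $f$ is bounded. Then
$$\Big\|\Big(\int_0^\infty\alpha(\cdot,t)^2\frac{dt}t\Big)^{1/2}\Big\|_{L^4(V)}\lesssim\e\,V(\C)^{1/8}\|f\|_{L^8(V)}.$$
\end{prop}

\begin{proof}
It suffices to sum over dyadic $t$. The sum is finite at every point. The use of reflections below is suggested by Mattila's study of symmetric measures \cite{Mattila}.

\emph{Step 1: three auxiliary quantities.} Define $s(x,t)$ like $\|M\|_{x,t}$, but with odd $\varphi$ supported in $B(0,4)$. Such a $\varphi$ is a fixed even cutoff times $\sum_{m\in\mathbb Z^2}c_m\sin(\pi m\cdot y/8)$, with $|c_m|\lesssim|m|^{-5}$. If $\varphi_m$ is the cutoff times the $m$-th sine, then $\sum_t\pm t^{-1}\varphi_m(y/t)$ satisfies the hypothesis of (C) up to a factor $C|m|^2$. Khintchine's inequality gives
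\be\label{eq-s}
\Big\|\sum_ts(\cdot,t)^2\Big\|_{L^2(V)}\lesssim\e^2\|f\|^2_{L^4(V)}.
\ee
Melnikov's identity (see \cite[Chapter 3]{Tbook}) gives $U_{V,V}=2|\mathcal C1|^2-4\operatorname{Re}\mathcal C(\overline{\mathcal C1})$, where $\mathcal C$ is the Cauchy transform with respect to $V$. Finally, let
$$\theta(x,t)=\int_t^{2t}V(B(x,r))\frac{dr}{r^2},\qquad J(x,t)=\theta(x,t)-\theta(x,2t).$$
Then $|J|+t|\nabla_xJ|\lesssim\e$. By (D) and Chebyshev's inequality, Lemma \ref{lem-JN} applies to $F(x,t)=\sum_{t'\ge t}J(x,t')^2$ with $A=C\e^2$. Together with (C), this gives
\be\label{eq-UJ}
\Big\|U_{V,V}+\sum_tJ(\cdot,t)^2\Big\|_{L^4(V)}\lesssim\e^2V(\C)^{1/4}.
\ee

\emph{Step 2: two centers of symmetry.} Let $\Lambda$ be a large power of $2$. Let $x'$ lie in the annulus $A_t(x)=B(x,t/\Lambda)\setminus B(x,t/16\Lambda)$, and let $\Gamma$ be the line through $x$ and $x'$. We claim that
\be\label{eq-rec}
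\alpha(x,t)\le C\Lambda^{-5}\alpha(x,8t/\Lambda)+C_\Lambda\big(s(x,t)+s(x',t)+\beta\big),
\ee
where $\beta=t^{-2}\int_{B(x,3t)}\dist(y,\Gamma)\,d|M|(y)$ and $C$ does not depend on $\Lambda$.

Normalize so that $t=1$, $x=0$ and $x'=(-d,0)$. Fix an even $\xi\in C_c^\infty(\R)$, supported in $d\le|u|\le5d$ and smooth at scale $d$, with $\sum_j\xi(u+2dj)=1$. Given a test function $\varphi$, let $F$ be the even part of $\varphi(u,0)$. Put $F^\#(u)=\sum_jF(u+2dj)$ and $G=\xi F^\#$.

The periodization of $F-G$ vanishes. Hence $F-G=\Psi(u)-\Psi(u+2d)$, where $\Psi$ is supported in $|u|\le3/2$ and $\|\Psi\|_{C^5}\le C_\Lambda$. This difference is the sum of $\Psi(u)-\Psi(-u)$, which is odd about $0$, and $\Psi(-u)-\Psi(u+2d)$, which is odd about $-d$. Extend these functions and the odd part of $\varphi(u,0)$ to the plane, using an even cutoff in $y_2$. Then $\varphi(y)-G(|y|)$ is the sum of a test function odd about $x$, one odd about $x'$, and a Lipschitz function supported in $B(0,3)$ that vanishes on $\Gamma$. Its integral against $M$ is bounded by the second term in \eqref{eq-rec}.

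Write $G=\frac{\int F}{2d}\xi+G_1$. Then $\int G_1=0$, and $d^k|G_1^{(k)}|\lesssim d^4$ for $k\le5$, by the Poincar\'e inequality for $F^\#$. The function $G_1(|y|)$ annihilates every flat measure through $0$. So its integral against $M$ is at most $C\Lambda^{-5}\alpha(0,8/\Lambda)$. Taking $\Pi=c\mathcal H^1|_\Gamma$ with $c=\frac1{2d}\int\xi(|y|)\,dM$ proves \eqref{eq-rec}.

\emph{Step 3: summation.} Fix $\Lambda$ so that $C\Lambda^{-5}\le\frac12$. Call $t$ \emph{good} for $x$ if
$$\sum_{t/64\Lambda\le t'\le4t}|J(x,t')|<\tfrac12\theta(x,t).$$
If $t$ is not good, we use $\alpha(x,t)\lesssim\theta(x,t)\mathcal M_Vf(x)$ and bound $\theta$ by twice this sum.

If $t$ is good, then $\frac12t'\theta(x,t)\le V(B(x,t'))\le3t'\theta(x,t)$ for dyadic $t'\in[t/16\Lambda,4t]$. Hence $V(A_t(x))\gtrsim V(B(x,4t))>0$. We average \eqref{eq-rec} over $x'\in A_t(x)$ with respect to $V$. Since $\dist(y,\Gamma)\lesssim t^2\mathfrak c(x,x',y)$ on $B(x,3t)$, the Cauchy--Schwarz inequality gives
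$$\avg_{A_t(x)}\beta^2\lesssim\mathcal M_V(|f|^2)(x)\int_{A_t(x)}\int\mathfrak c(x,x',y)^2\,dV(y)\,dV(x').$$
Summing over $t$ and absorbing the first term of \eqref{eq-rec}, we find
$$\sum_t\alpha^2\lesssim\sum_ts^2+\sum_{t\text{ good}}\avg_{A_t(x)}s(\cdot,t)^2+\mathcal M_V(|f|^2)\Big(U_{V,V}+\sum_tJ^2\Big).$$
For good $t$ and $x'\in A_t(x)$ we have $V(A_t(x))\gtrsim V(B(x',t))$. So the $V$-integral of the middle term against any $\phi\ge0$ is at most $C\int(\sum_ts^2)\mathcal M_V\phi\,dV$. The proposition now follows from \eqref{eq-s}, \eqref{eq-UJ} and H\"older's inequality.
\end{proof}

A \emph{null form at scale $t$} will mean a finite sum $T(M,M')$ of products
$$\big(t^{-1}k(\cdot/t)*M\big)\cdot\big(t^{-1}k'(\cdot/t)*M'\big)$$
such that $T(\Pi,\Pi)\equiv0$ for every flat $\Pi$. Here $k\in C_c^\infty(B(0,1))$ and $|\nabla^jk'(y)|\le C_j(1+|y|)^{-2-j}$. If $T$ is a null form, so is $t\nabla T$. Put $\tilde\alpha(x,t)=\sum_{j\ge0}2^{-j}\alpha(x,2^jt)$.

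\begin{lemma}\label{lem-null}
For a null form at scale $t$, with a constant depending on its kernels,
$$|T(M,M)(x)|^2\lesssim\frac{|M|(B(x,2t))}t\cdot\frac1t\int_{B(x,2t)}\tilde\alpha(y,t)^2\,d|M|(y).$$
\end{lemma}

\begin{proof}
Put $\|M\|_*=\sum_{j\ge0}2^{-j}\|M\|_{x,2^jt}$. A dyadic decomposition of $k'$ gives $|T(M,M')(x)|\lesssim\|M\|_{x,t}\|M'\|_*$.

Let $y\in B(x,2t)$, and let $\Pi_j$ realize $\alpha(y,2^jt)$. The quantity $\|\Pi_j-\Pi_{j+1}\|_{y,r}$ does not depend on $r$, so it is $\lesssim\alpha(y,2^jt)+\alpha(y,2^{j+1}t)$. Hence $\|M-\Pi_0\|_*\lesssim\tilde\alpha(y,t)$.

For $i=1,2$, put $n_i=t^{-1}|M|(B(x,it))$ and $\alpha_i=\inf_{B(x,it)}\tilde\alpha(\cdot,t)$. Taking $y\in B(x,t)$ and using $\|\Pi_0\|_*\lesssim\|\Pi_0\|_{y,t}$, we get $\|M\|_*\lesssim n_2+\alpha_1$. We have $|T(M,M)|\lesssim n_1\|M\|_*$. The identity $T(M,M)=T(M-\Pi_0,M)+T(\Pi_0,M-\Pi_0)$ also gives $|T(M,M)|\lesssim\alpha_2(\|M\|_*+\alpha_2)$. Since $\alpha_2\le\alpha_1$,
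$$|T(M,M)(x)|\lesssim\min(n_1,\alpha_2)(n_2+\alpha_1)\le n_1\alpha_1+n_2\alpha_2.$$
This implies the assertion.
\end{proof}

\section{Collars of a flat boundary}\label{sec-flat}

In this section $V\in C_c^\infty(\C)$ satisfies $0\le V\le L$ and $\cn V\le\e$, where $\e$ is smaller than an absolute constant. Put $\e_r=\min(\e,Lr)$.

Identify $\R^3$ with the imaginary quaternions, and let $D=\mathbf i\p_2-\mathbf j\p_1$ act on quaternion-valued functions. Then $D^2=-\Delta$, and $D^{-1}$ is convolution with $(\mathbf jx_1-\mathbf ix_2)/2\pi|x|^2$. By (C), the equation $\psi=1+D^{-1}(V\psi)$ has a unique solution in $L^{16}(V)$. It defines a smooth solution of $D\psi=V\psi$ on $\C$ that tends to $1$ at infinity. For a disc $B$, write $\psi_B$ for the Lebesgue mean and $\|\psi\|_B=(\avg_B|\psi|^{16})^{1/16}$.

\begin{lemma}\label{lem-spinor}
The function $\psi$ has no zeros. For every disc $B$ of radius $r$,
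\begin{gather}
\|\psi-\psi_B\|_B\lesssim\e\min\{1,(Lr/\e)^{3/4}\}\,|\psi_B|,\label{eq-osc}\\
\int_B|\psi|^{16}dV\lesssim|\psi_B|^{16}V(2B).\label{eq-Lp}
\end{gather}
If $\psi'$ is another solution on $B$ and $0<s<1$, there is a quaternion $c$ with $\|\psi'-\psi c\|_{sB}\lesssim s^{4/5}\|\psi'\|_B$.
\end{lemma}

\begin{proof}
Let $\phi$ be any solution on $B$. For a constant $m$ and a cutoff $\chi$ supported in $B$,
\be\label{eq-rep}
\chi(\phi-m)=D^{-1}(\chi V\phi)+D^{-1}\big((D\chi)(\phi-m)\big).
\ee
Take $m=0$, and put $N(s)=\|\phi\|_{L^{16}(V|_{sB})}$. For $\frac34\le s<s'\le1$, (C) gives
$$N(s)\le C\e N(s')+C(s'-s)^{-2}V(B)^{1/16}\|\phi\|_B.$$
By iteration, $N(\frac34)\lesssim V(B)^{1/16}\|\phi\|_B$.

Now let $\chi=1$ on $\frac58B$ and be supported in $\frac34B$. H\"older's inequality, together with $\int_B|x-y|^{-29/30}dV(y)\lesssim\e_rr^{1/30}$, gives
$$|D^{-1}(\chi V\phi)(x)|^{16}\lesssim(\e_rr^{1/30})^{15}\int_{\frac34B}\frac{|\phi(y)|^{16}}{|x-y|^{3/2}}\,dV(y).$$
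Hence $\|D^{-1}(\chi V\phi)\|_B\lesssim\e_r\|\phi\|_B$. The last term $h$ of \eqref{eq-rep} satisfies $|h|+r|\nabla h|\lesssim\|\phi-m\|_B$ on $\frac12B$. For $\sigma<\frac12$ we conclude that
\be\label{eq-decay}
\|\phi-\phi_{\sigma B}\|_{\sigma B}\le C\sigma\|\phi-\phi_B\|_B+C_\sigma\e_r\|\phi\|_B.
\ee
Fix $\sigma$ with $C\sigma\le\frac14\sigma^{4/5}$. On a disc containing the support of $V$, the same H\"older estimate gives $\|\psi-1\|_B\lesssim\e_r$. Iterating \eqref{eq-decay} from such a disc proves \eqref{eq-osc}, and then \eqref{eq-Lp}. The right side of \eqref{eq-osc}, divided by $|\psi_B|$, is summable over small dyadic scales. So $\psi$ has no zeros.

For the last statement, apply \eqref{eq-decay} to $\phi=\psi'-\psi c$. Replace $c$ by $c+\psi_{\sigma B}^{-1}\phi_{\sigma B}$. By \eqref{eq-osc}, the new difference has norm at most $\sigma^{4/5}\|\phi\|_B$ on $\sigma B$. Iterate, starting from $c=0$.
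\end{proof}

Put $\rho=|\psi|^2$ and $n=\bar\psi\mathbf k\psi$. The equation $D\psi=V\psi$ implies that $\bar\psi(\mathbf i\,dx_1+\mathbf j\,dx_2)\psi$ is closed. Its primitive $X:\C\to\R^3$ has normal $n/\rho$ and satisfies
$$dX\cdot dX=\rho^2|dx|^2,\qquad\Delta X=M:=2Vn.$$
Fix a radial mollifier $\eta\ge0$ supported in $B(0,\frac14)$, and let $\eta_t=t^{-2}\eta(\cdot/t)$. On the half-space $\C\times[0,\infty)$, with Euclidean metric $g_E$, define
$$\mathbf X=\eta_t*X+t\,\eta_t*n,\qquad q=\eta_t*\rho^2,\qquad\hat g_V=q^{-1}d\mathbf X\cdot d\mathbf X.$$
These are smooth up to $t=0$. Put
$$\omega_V=\sum_{k=1}^5t^k|\nabla^k_{x,t}\log q|,\qquad\nu_V(x)=\iint P_t(x-y)\,\omega_V(y,t)^2\,dy\,\frac{dt}{t^2}.$$
We write $T=O_k(u)$ if $t^j|\nabla^jT|\lesssim u$ for $j\le k$. We write $T=O_\infty(u)$ if this holds for every $k$, with constants depending on $k$.

\begin{prop}\label{prop-flat}
\begin{enumerate}
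\item[(i)] $\hat g_V=g_E+O_\infty(\e)$, the metric $q\hat g_V$ is flat, and $t\nabla\log q=O_\infty(\e\min\{1,(Lt/\e)^{3/4}\})$.
\item[(ii)] At $t=0$ we have $\hat g_V=g_E$ and $\p_tq=0$, and the mean curvature of $\hat g_V$ is $2V$.
\item[(iii)] $\cn{\nu_V}\lesssim\e^4$.
\end{enumerate}
\end{prop}

\begin{proof}
The form $d\mathbf X$ equals $\eta_t*dX+(\eta_t*n)\,dt$, plus averages of $dX$ and $n$ against kernels of mean zero at scale $t$. By \eqref{eq-osc}, with $m=\psi_{B(x,t)}$,
$$d\mathbf X=\bar m(\mathbf i\,dx_1+\mathbf j\,dx_2+\mathbf k\,dt)m+O(\e|m|^2),\qquad q=|m|^4(1+O(\e)).$$
Further derivatives involve only kernels of mean zero. This proves (i).

At $t=0$ we have $\p_t\mathbf X=n$, $q=\rho^2$ and $\p_tq=0$. The surface $X$ has mean curvature $2V/\rho$ with respect to the outward normal $-n/\rho$. This proves (ii). We prove (iii) in three steps.

\emph{Step 1: the Gauss equation as a sum of null forms.} For a symmetric tensor $T$, let $\inc T=\p_2^2T_{11}+\p_1^2T_{22}-2\p_1\p_2T_{12}$. For functions $f$ and $u$,
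$$\inc(df\otimes df)=-2\det\nabla^2f,\qquad\inc(u\nabla^2f)=\operatorname{cof}\nabla^2f:\nabla^2u.$$
Hence $\Delta\rho^2=-2\sum_a\det\nabla^2X^a$.

Let $\zeta$ be the compactly supported radial function with $\nabla\zeta=-y\eta$. Then $t\p_t\eta_t=\Delta(\zeta(\cdot/t))$. Differentiating $\det\nabla^2(\eta_t*X^a)$ in $t$, we obtain
$$\Delta\rho^2=2\int_0^\infty\inc T^0_t\,\frac{dt}t,\qquad T^0_t=(\zeta(\cdot/t)*M)\cdot\nabla^2(\eta_t*X).$$
The form $T^0_t$ is a product of the type in Lemma \ref{lem-null}, with $k=\zeta$ and $k'=\nabla^2\Delta^{-1}\eta$, but it is not yet null.

Consider $\Pi=c\mathcal H^1|_\Gamma$, and let $u$ be the signed distance to $\Gamma$. Then $T^0_t(\Pi,\Pi)=|c|^2F(u/t)\,du\otimes du$, for a fixed even $F\in C_c^\infty[-\frac14,\frac14]$. The function $F-\frac12F(\cdot/2)$ is even with integral zero. So it equals $G''$ for an even $G\in C_c^\infty[-\frac12,\frac12]$. By Abel inversion, there are radial $k_1,k_2\in C_c^\infty(B(0,1))$ whose integrals over a line at distance $u$ from the origin are $G(u)$ and, for $|u|\le\frac12$, $1$. Then
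$$T_t=T^0_t-\tfrac12T^0_{2t}-\nabla^2\big[(k_1(\cdot/t)*M)\cdot(k_2(\cdot/t)*M)\big]$$
is a null form. Since $\inc$ annihilates Hessians,
\be\label{eq-gauss}
\Delta\rho^2=4\int_0^\infty\inc T_t\,\frac{dt}t.
\ee

\emph{Step 2: a Carleson estimate.} Put $\rho_t=|\eta_t*\psi|^2$. By \eqref{eq-osc}, $q\approx\rho_t^2$ and $t|\nabla_{x,t}\log\rho_t|\lesssim\e$. By \eqref{eq-Lp}, $|M|(B(x,2t))\lesssim\e t\rho_t(x)$. Define
$$a(y,t)=\e\,\frac{\rho(y)\,\tilde\alpha(y,t)^2}{\rho_t(y)^3},\qquad Z(x,t)^2=\frac1t\int_{B(x,3t)}a(y,t)\,dV(y).$$
Lemma \ref{lem-null} gives
\be\label{eq-T}
|T_t|+t^2|\nabla^2T_t|\lesssim\rho_t(x)^2Z(x,t)\quad\text{on }B(x,t).
\ee
We claim that $a$ is Carleson for $V$ with constant $C\e^3$.

Given $Q$, apply \eqref{eq-rep} on the concentric disc $B$ of radius $8\ell(Q)$, with $m=\psi_B$. For $x\in Q$ and $t\le\ell(Q)$,
$$\eta_t*\psi-m=\eta_t*D^{-1}(\chi V\psi)+O(\e|m|).$$
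The first term on the right is bounded by a constant times the sum of the maximal truncated transform of $\chi V\psi$ and $\e\mathcal M_V(\chi\psi)$. By the weak type bound in (C) and \eqref{eq-Lp}, Lemma \ref{lem-JN} applies to $F=\log\rho_t$ with $A=C\e$. Thus $\int_Qe^{8F_Q}dV\lesssim V(2Q)$.

Let $\rho_Q$ be the value of $\rho_{\ell(Q)}$ at the center of $Q$. On $Q$ we have $\rho/\rho_t^3\lesssim e^{4F_Q}\rho_Q^{-2}$ for $t\le\ell(Q)$. For $t\ge\ell(Q)$ we have $\alpha\lesssim\e\rho_t\lesssim\e\rho_Q(t/\ell(Q))^{C\e}$. Hence, on $Q$,
$$\int_0^{\ell(Q)}a\,\frac{dt}t\lesssim\e\,e^{4F_Q}\Big(\e^2+\rho_Q^{-2}\int_0^{\ell(Q)}\alpha^2\,\frac{dt}t\Big).$$
By Proposition \ref{prop-alpha} for $M|_{3Q}$, and by \eqref{eq-Lp}, the bracket has $L^2(V|_Q)$ norm at most $C\e^2V(CQ)^{1/2}$. The claim follows from the Cauchy--Schwarz inequality.

\emph{Step 3: the bound for $\omega_V$.} Put
$$a_1(y,s)=\int_0^s\Big(\frac ts\Big)^{1/2}a(y,t)\frac{dt}t,\qquad W(x,s)^2=\frac1s\int_{B(x,8s)}a_1(y,s)\,dV(y).$$
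Then $a_1$ is also Carleson with constant $C\e^3$. We have $Z(x,t)\lesssim W(x,2t)$, and $W(x,s)\lesssim W(x,s')$ for $s\le s'\le2s$. For $t\le s$,
$$\avg_{B(x,s)}Z(\cdot,t)^2\lesssim\frac ts\cdot\frac1s\int_{B(x,4s)}a(y,t)\,dV(y).$$

At height $s$, every scaled derivative $s^k\nabla^{k-1}\p_sq$ has the form $\kappa(\cdot/s)*\Delta\rho^2$ with $\kappa\in C_c^\infty(B(0,1))$. Insert \eqref{eq-gauss}, and for $t\le s$ move the derivatives in $\inc$ onto $\kappa$. By \eqref{eq-T} and the slow variation of $\rho_t$,
\begin{align*}
\frac{s^k|\nabla^{k-1}\p_sq|}{\rho_s^2}&\lesssim\int_0^s\Big(\frac st\Big)^{\frac1{10}}\avg_{B(x,s)}Z(\cdot,t)\frac{dt}t+\int_s^\infty\Big(\frac st\Big)^{\frac{19}{10}}Z(x,t)\frac{dt}t\\
&\lesssim\int_s^\infty\Big(\frac st\Big)^{\frac9{10}}W(x,t)\frac{dt}t.
\end{align*}
Purely horizontal derivatives are recovered from $\nabla_x^kq=-\int_t^\infty\nabla_x^k\p_sq\,ds$. Therefore $\omega_V(x,t)\lesssim\int_t^\infty(t/s)^{4/5}W(x,s)\,ds/s$, and so
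$$\omega_V(x,t)^2\lesssim\int_t^\infty\Big(\frac ts\Big)^{3/2}W(x,s)^2\,\frac{ds}s.$$
Since $P_t*1_{B(0,8s)}\lesssim s^2P_s$ for $t\le s$, it follows that
$$\nu_V(x)\lesssim\iint P_s(x-y)\,a_1(y,s)\,dV(y)\frac{ds}s.$$
Lemma \ref{lem-bal} now gives (iii).
\end{proof}

Near the boundary, the construction is almost local and almost independent of the coordinate.

\begin{lemma}\label{lem-overlap}
Let $\gamma=e^{2w}|dx|^2=e^{2w'}|dx'|^2$ in two holomorphic coordinates. Let $V,V'$ be as above, and suppose $V|dx|=V'|dx'|$ on a fixed disc about a point $p$. Put $z=e^wt=e^{w'}t'$. Then over $p$,
$$e^{2w}(\hat g_V-g_E)-e^{2w'}(\hat g_{V'}-g_E')=O_\infty(z^{3/4}),$$
with constants depending on the disc and the coordinates, but not on $V,V'$.
\end{lemma}

\begin{proof}
Write $x=x_1+\mathbf kx_2$, so that $D=-2\mathbf j\p_x$, and let $x'=f(x)$. If $\psi'$ is the solution for $V'$, then $\tilde\psi=\overline{(\p f)^{1/2}}\,(\psi'\circ f)$ solves $D\tilde\psi=V\tilde\psi$ on the disc. It defines the same form $dX$ as $\psi'$. By \eqref{eq-osc}, the size of $\tilde\psi$ at scale $t$ is at least $ct^{C\e}$ times its size on the fixed disc. So Lemma \ref{lem-spinor} shows that $\tilde\psi=\psi c$ on $B(p,t)$, up to a relative error $O(t^{3/4})$ in $L^{16}$.

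The metric $\hat g$ and its scaled derivatives are smooth functions of weighted means of quadratic and quartic polynomials in the spinor over such discs. The construction is invariant under $\psi\mapsto\psi c$ and commutes with similarities. Finally, at scale $t$ the map $(x,t)\mapsto(x',t')$ is a similarity up to a relative error $O(t)$, with all derivatives.
\end{proof}

\section{Deforming the mean curvature}\label{sec-deform}

Let $(\Omega,g)$ be as in Theorem \ref{thm-deform}. Constants may now depend on $g$ and the charts. Write $g=dz^2+\gamma_z$ near $\Sigma$, and use $z$ in place of $t$ in the notation $O_k$.

In the $i$-th chart, let $\gamma=e^{2w_i}|dx|^2$ and $t=e^{-w_i}z$. Let $\{\chi_i\}$ be a partition of unity supported in the discs $\mathbb D_1$. Let $\tilde\chi$ be a cutoff equal to $1$ on $\mathbb D_{3/2}$ and supported in $\mathbb D_2$.

Given a smooth $V$ on $\Sigma$ with $0\le V\le L$ and $\cn V\le\e$, apply Section \ref{sec-flat} to $V_i=\tilde\chi e^{w_i}V$. This gives $\hat g_i$, $q_i$ and $\omega_i=\omega_{V_i}$. With $d$ the chordal distance for a fixed embedding of $\Sigma$ in Euclidean space, define for $0<z\le1$
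$$\omega(x,z)^2=\e^{1/5}z^{6/5}+\sum_i\int_0^1\!\!\int_{\mathbb D_2}\frac{z^{6/5}t^{-1/2}\,\omega_i(y,t)^2}{(z^2+t^2+d(x,y)^2)^{27/20}}\,dy\,\frac{dt}t.$$
Define the \emph{cost} $\mathcal B[V]\ge0$ by
$$\int_0^1\omega(x,z)^2\,\frac{dz}{z^2}=5\e^{1/5}+\mathcal B[V](x).$$

\begin{lemma}\label{lem-weight}
\begin{enumerate}
\item[(i)] $\omega=O_\infty(\omega)$, the function $z^{-3/5}\omega$ is nonincreasing in $z$, and for $z'\le z$,
$$\avg_{B(x,Cz)}\omega(\cdot,z')^2\lesssim(z'/z)^{1/2}\omega(x,z)^2.$$
\item[(ii)] For small $z$, $z\nabla\log q_i=O_2(\omega)$ over $\operatorname{supp}\chi_i$.
\item[(iii)] $\cn{\mathcal B[V]}\lesssim\e^4$, and $\omega\lesssim\e^{1/10}$ for $z\le\frac12$.
\item[(iv)] $\mathcal B[V]\lesssim\e L$. For fixed $\e$ and $L$, the functions $\mathcal B[V]$ are equicontinuous, and $V\mapsto\mathcal B[V]$ is continuous in the uniform topology.
\end{enumerate}
\end{lemma}

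\begin{proof}
The properties in (i) hold for the square root of the kernel, uniformly in $(y,t)$. For the last one, if $t+d(x,y)\lesssim z$, the average of the kernel at height $z'$ is $\lesssim z^{-2}(z'/t)^{1/2}$, while its value at $(x,z)$ is $\approx z^{-2}(z/t)^{1/2}$. In the remaining case the ratio is $\lesssim(z'/z)^{6/5}$.

The kernel is $\approx z^{-2}$ when $t\approx z$ and $d\lesssim z$. So (ii) follows from the Sobolev inequality on boxes of size $z$.

The integral of the kernel against $dz/z^2$ is $\lesssim t^{-1}P_t(d)$. Hence the $i$-th term of $\mathcal B[V]$ is $\lesssim\nu_{V_i}$ on $\mathbb D_3$, and $\lesssim\inf_{\mathbb D_2}\nu_{V_i}\lesssim\e^4$ elsewhere. Proposition \ref{prop-flat}(iii) and (A) give the first part of (iii). The second part follows from
$$\omega(x,z)^2\lesssim z^{-1}\int_{B(x,z)}(\e^{1/5}+\mathcal B[V]).$$

Finally, $\omega_i^2\lesssim\e^2\min\{1,(Lt/\e)^{3/2}\}$ by Proposition \ref{prop-flat}(i). Integration against $dt/t^2$ gives $\mathcal B[V]\lesssim\e L$ and a uniform $C^{1/2}$ bound. The solution $\psi$ depends continuously on $V$, so dominated convergence completes (iv).
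\end{proof}

\begin{prop}\label{prop-glue}
There is a constant $C_1$ with the following property. If $z_1>0$ is small, and $\e$ is small depending on $z_1$, then there is a metric $g'$ of positive scalar curvature which equals $g$ outside $\{z<z_1\}$, induces $\gamma$ on $\Sigma$, and satisfies $|g'-g|\lesssim\e^{1/10}$ and
$$H_{g'}\ge H_g+2V-C_1\big(\e^{1/5}+\mathcal B[V]\big).$$
\end{prop}

\begin{proof}
We work in $\{z\le z_1\}$. Implicit constants do not depend on $V$ or $z_1$, and $C_V$ denotes a constant that may. Let $\dv$ be the divergence of $g$. For a metric $\bar g$, put
$$J_{\bar g}=\frac{dv_{\bar g}}{dv_g},\qquad\mathcal R(\bar g)=J_{\bar g}R_{\bar g},\qquad\mathcal L_{\bar g}h=J_{\bar g}(\dv_{\bar g}h-d\tr_{\bar g}h)^\sharp.$$
Suppose that $\bar g-g$ is small in the sense of $O_2$, and that $h=O_2(u)$ with $u$ small. The first variation formula and Taylor's theorem give the pointwise estimate
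\be\label{eq-lin}
\mathcal R(\bar g+h)=\mathcal R(\bar g)+\dv\mathcal L_{\bar g}h+O(u|\Ric_{\bar g}|+u^2/z^2).
\ee
If $\bar g=g$ and $h=0$ at $z=0$, then on $\Sigma$,
\be\label{eq-flux}
H_{\bar g+h}-H_{\bar g}=-\tfrac12\tr_\gamma\p_zh=\tfrac12\langle\mathcal L_{\bar g}h,\p_z\rangle.
\ee

\emph{Step 1: patching the collars.} Put
$$g_i=e^{2w_i}\hat g_i,\qquad g_0=g+\sum_i\chi_ie^{2w_i}(\hat g_i-g_E).$$
Then $g_0=g+O_\infty(\e)$. At $z=0$ we have $g_0=g$ and, by \eqref{eq-flux}, $H_{g_0}=H_g+2V$. Over $\operatorname{supp}\chi_i$, Lemma \ref{lem-overlap} gives $g_0-g_i=O_\infty(z^{3/4})$.

With $v_i=\log q_i-2w_i$, the metric $e^{v_i}g_i$ is flat. Therefore
$$R_{g_i}=2\Delta_{g_i}v_i+\tfrac12|\nabla v_i|_{g_i}^2,\qquad|\Ric_{g_i}|\lesssim|\nabla^2v_i|+|\nabla v_i|^2.$$
Define
$$b^V=\sum_i\chi_i\big(2J_{g_i}\nabla^{g_i}v_i+\mathcal L_{g_i}(g_0-g_i)\big).$$
Let $u=\omega+z^{3/4}$. By Lemma \ref{lem-weight}(ii) and \eqref{eq-lin},
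$$b^V=O_2(u/z),\qquad|\Ric_{g_0}|\lesssim u/z^2,\qquad|\mathcal R(g_0)-\dv b^V|\lesssim u^2/z^2.$$
The terms involving $\nabla\chi_i$ are $\lesssim u/z\lesssim u^2/z^2$, so they are included in the last bound. By \eqref{eq-flux} and Proposition \ref{prop-flat}(ii), $\langle b^V,\p_z\rangle=2H_g$ on $\Sigma$.

The same statements hold for $V=0$, in which case $g_0=g$. Put $b=b^V-b^0$ and $e=\mathcal R(g_0)-R_g-\dv b$. By Proposition \ref{prop-flat}(i), we also have the cruder bounds $b=O_2(\e/z)$ and $|e|+|\Ric_{g_0}-\Ric_g|\lesssim\e/z^2$. Now $\min(\e,z^{3/4})\le\omega$ and $\min(\e,z^{3/2})\le\omega^2$. Combining the two sets of bounds gives
\be\label{eq-errors}
b=O_2(\omega/z),\qquad|e|\lesssim\omega^2/z^2,\qquad|\Ric_{g_0}|\lesssim1+\omega/z^2.
\ee
Moreover, $b$ is tangent to $\Sigma$ at $z=0$.

The weight $\omega$ is not smooth at $z=0$, so we replace it by
$$\hat\omega(x,z)=\frac z{z+z_2}\,\omega(x,z+z_2),\qquad0<z_2\ll z_1.$$
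We have $\hat\omega\lesssim\omega$, and $\hat\omega\approx\omega$ for $z\ge z_2$. For $z\le z_2$, $\hat\omega/z\gtrsim\e^{1/10}z_2^{-2/5}$. Since $b$, $e$ and $g_0$ are smooth up to $\Sigma$, \eqref{eq-errors} holds with $\hat\omega$ once $z_2$ is small, depending on $V$. By Lemma \ref{lem-weight}(i), with constants independent of $z_2$,
\be\label{eq-hat}
\int_0^z\avg_{B(x,Cz)}\hat\omega(\cdot,s)\frac{ds}s\lesssim\hat\omega(x,z),\qquad\int_z^{z_1}\frac{\hat\omega^2}{s^2}\,ds\lesssim\e^{1/10}\frac{\hat\omega}z.
\ee

\emph{Step 2: an approximate right inverse of $\mathcal L_{g_0}$.} We use the conic operator of \cite{MaoTao}. Let $\phi(\xi)$ be smooth on $\R^3\setminus\{0\}$, homogeneous of degree $-3$, supported in a narrow cone about the positive $t$-axis, and of integral $1$ over the unit sphere. Then $\p_j(\xi^j\phi)=\delta_0$ and $\p_j(\xi^i\xi^j\phi)=\xi^i\phi$. For a vector field $Y$ on $t\ge0$, extended by zero, the symmetric tensor
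$$\pi^{ij}=(\xi^i\phi)*Y^j+(\xi^j\phi)*Y^i-\p_k(\xi^i\xi^j\phi)*Y^k$$
therefore satisfies $\p_j\pi^{ij}=Y^i$. Thus $K_0Y=\pi-\frac12(\tr\pi)g_E$ solves $\dv_{g_E}h-d\tr_{g_E}h=Y$.

The operator $K_0$ has the form $\int_0^t\!\int k(y)Y(x-sy,t-s)\,dy\,ds$, with $k\in C_c^\infty$. So it preserves smoothness up to $t=0$, and $K_0Y$ vanishes there. Put $KY=\sum_iK_0(e^{4w_i}\chi_iY)$, each term being computed in its own chart.

Let $[Y]$ be the supremum, over boxes of size comparable to their height $z$, of the scale-invariant $C^{1,1/2}$ norm of $Y$ divided by $\hat\omega/z$. The kernel of $K_0$ is homogeneous of degree $-2$ and smooth away from the origin. The Schauder estimate controls the contribution of heights above $z/2$, and the first inequality in \eqref{eq-hat} controls the rest. Hence $KY$ has scale-invariant $C^{2,1/2}$ norm $\lesssim[Y]\hat\omega$.

In each chart, $g_0=e^{2w_i}g_E+O_\infty(\e+z)$. So $\mathcal P=I-\mathcal L_{g_0}K$ satisfies
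$$[\mathcal PY]\le C(\e+z_1)[Y]\le\tfrac12[Y].$$
Since $g_0-e^{2w_i}g_E$ is smooth and vanishes at $z=0$, we also have $\mathcal PY=O_1(C_V[Y]\hat\omega)$. In particular, $\mathcal PY=0$ on $\Sigma$ and $|\dv\mathcal PY|\le C_V[Y]$.

\emph{Step 3: the correction.} Write $dv_g=m\,dz\,dA$. For a large constant $A$, put
$$Y=-b-\frac Am\Big(\int_z^{z_1}\frac{m\hat\omega^2}{s^2}\,ds\Big)\p_z,\qquad h=\sum_{j<N}K\mathcal P^jY.$$
If $A\e^{1/10}\le1$, then $[Y]\lesssim1$ by \eqref{eq-errors} and \eqref{eq-hat}. So $h=O_2(\hat\omega)$, uniformly in $A$ and $N$. The tensor $h$ is smooth, vanishes on $\Sigma$, and satisfies $\mathcal L_{g_0}h=Y-\mathcal P^NY$. Since $\dv Y=-\dv b+A\hat\omega^2/z^2$, formula \eqref{eq-lin} gives
$$\mathcal R(g_0+h)\ge R_g+(A-C)\frac{\hat\omega^2}{z^2}-C\hat\omega-C_V2^{-N}.$$
Choose $A>C$, then $\e$ small, and then $N$ large. The right side is then positive. By \eqref{eq-flux},
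$$H_{g_0+h}=H_g+2V-\frac A2\int_0^{z_1}\frac{m\hat\omega^2}{s^2}\,ds\ge H_g+2V-C_1(\e^{1/5}+\mathcal B[V]).$$
On $z_1/2\le z\le z_1$, the tensor $g_0+h-g$ has $C^2$ norm at most $Cz_1^{-2}\e^{1/10}$. As $R_g>0$, we can cut it off there and keep the scalar curvature positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-deform}]
Fix a small $z_1<\delta$, then a small $\e$, and take $\e_1=\e^2$. Let $L=1+\sup\mu$ and $\mathcal K=\{f\in C^0(\Sigma):0\le f\le L\}$. For a heat operator $S=e^{s\Delta_\gamma}$, define
$$V_f=\min\{1,\e/\cn{Sf}\}\,Sf,\qquad\Phi(f)=\tfrac12\big(\mu+C_1\mathcal B[V_f]\big).$$
The Cauchy norm is continuous in the uniform topology, since the truncated Cauchy transforms are uniformly bounded on $L^2(\mathbb D_2,dx)$. By Lemma \ref{lem-weight}(iv), $\Phi$ maps $\mathcal K$ continuously into an equicontinuous subset of $\mathcal K$. This subset can be chosen independently of $s$. Choose $s$ so that $S$ moves its elements by at most $\e^2$.

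Schauder's theorem gives $f=\Phi(f)$. By (A) and Lemma \ref{lem-weight}(iii), $\cn{Sf}\lesssim\e^2$. Hence $V_f=Sf$, and $V=V_f$ satisfies
$$2V\ge\mu+C_1\mathcal B[V]-2\e^2.$$
Proposition \ref{prop-glue} now gives a metric with all the required properties, except that its mean curvature is $H_g-\delta+\mu+a$ for some smooth $a>0$.

Lowering the mean curvature is standard; compare \cite{BH}. Write the metric as $dz^2+\gamma_z$ in its own Fermi coordinates. Replace $\gamma_z$ by
$$\big(1+a\,\chi(z)\,\tau(1-e^{-z/\tau})\big)\gamma_z,$$
where $\chi$ is a cutoff equal to $1$ near $0$. This lowers the mean curvature by exactly $a$. It changes the scalar curvature by $2a\chi\tau^{-1}e^{-z/\tau}(1+o(1))+o(1)$, uniformly as $\tau\to0$. A small $\tau$ completes the proof.
\end{proof}

\section{Applications to fill-ins}\label{sec-apps}

We first compare the Cauchy norm with the Dirac operator $\mathcal D$ of $(\Sigma,\gamma)$.

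\begin{lemma}\label{lem-green}
If $\mathcal D$ is invertible for a given spin structure, then for all $H>0$,
$$\|H^{1/2}\mathcal D^{-1}H^{1/2}\|_{L^2\to L^2}\approx\cn H,$$
with constants independent of $H$.
\end{lemma}

\begin{proof}
The left side is the norm $N$ of the operator on $L^2(H\,dA)$ whose kernel is the Green kernel of $\mathcal D$. This kernel is smooth off the diagonal. By conformal covariance, in a chart it is a smooth kernel plus an off-diagonal matrix. The two entries of that matrix are $1/(x-y)$ and its conjugate, multiplied by smooth nonvanishing factors.

Multiplying a kernel by a fixed smooth function of $(x,y)$ increases its norm by a bounded factor, as one sees by expanding that function in products of eigenfunctions. Multiply the first entry by $x-y$ and by a suitable smooth function supported near the diagonal. The result is a nonnegative kernel that is at least $1$ on $B\times B$, for any given disc $B$ of a fixed small radius. Hence $\int H\lesssim N$.

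Bounded kernels have norm $\lesssim\int H$ on $L^2(H\,dA)$. Subtracting the smooth part therefore gives $\cn H\lesssim N$. Conversely, a partition of unity gives $N\lesssim\cn H+\int H\lesssim\cn H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
(i) Let $(\Omega,g)$ be a fill-in with $H_g>0$. Solve $-\Delta u=1$ with $u=0$ on $\Sigma$ and $\p_\nu u=0$ on the other boundary components. For small $s>0$, the metric $(1+su)^4g$ is a fill-in with positive scalar curvature and positive mean curvature on $\Sigma$. So we may assume $R_g>0$.

Apply Theorem \ref{thm-deform} with $\delta<\min H_g$, small enough that the other boundary components are unaffected, and with $\mu=H$. If $\cn H\le\e_1$, we obtain a fill-in of positive scalar curvature whose mean curvature is greater than $H$. We then lower it to $H$ as above.

(ii) We recall the argument of \cite{HM}, to cover additional boundary components. After passing to the orientation cover if necessary, the fill-in is spin and all its boundary components have $H\ge0$. The boundary spinors split under the projections $P_\pm=\frac12(1\pm i\nu\cdot)$, and $\mathcal D$ exchanges the two summands.

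Given $\varphi$ on $\Sigma$, solve the MIT bag problem for a harmonic spinor $\Psi$, with $P_+\Psi=P_+\varphi$ on $\Sigma$ and $P_+\Psi=0$ on the rest of the boundary. The Lichnerowicz formula gives
$$0\le\int_\Sigma2\operatorname{Re}\langle\mathcal DP_+\varphi,P_-\Psi\rangle-\frac H2|\Psi|^2\le\int_\Sigma\frac2H|\mathcal DP_+\varphi|^2-\frac H2|P_+\varphi|^2.$$
Adding the same inequality for $P_-$ yields $\int H|\varphi|^2\le4\int H^{-1}|\mathcal D\varphi|^2$. Thus $\mathcal D$ is invertible and
\be\label{eq-HM}
\|H^{1/2}\mathcal D^{-1}H^{1/2}\|\le2.
\ee
As $\Sigma$ has finitely many spin structures, Lemma \ref{lem-green} proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dirac}]
The Dirac operator of $H^2\gamma$ is unitarily equivalent to $H^{-1/2}\mathcal DH^{-1/2}$, and its spectrum is symmetric. Hence $\lambda_1(H^2\gamma)^{-1}=\|H^{1/2}\mathcal D^{-1}H^{1/2}\|$. The upper bound is \eqref{eq-HM} applied to $\lambda H$. The lower bound follows from Theorem \ref{thm-main}(i) and Lemma \ref{lem-green}.
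\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-capacity}]
By Tolsa's theorem \cite{Tacta}, analytic capacity satisfies
$$\capa(E)\approx\sup\{\mu(E):\operatorname{supp}\mu\subset E,\ \cn\mu\le1\}.$$
If $H>0$ has a fill-in, Theorem \ref{thm-main}(ii) therefore gives $\int_UH\lesssim\capa(\overline U)$ for small neighborhoods $U$ of $E$. Analytic capacity is continuous along decreasing sequences of compact sets, so $\mathfrak m(E)\lesssim\capa(E)$.

Conversely, let $\mu$ be supported in $E$ with $\cn\mu\le1$. Lemma \ref{lem-bal}, applied to the indicator function of $[t,2t]$, shows that $\cn{\eta_t*\mu}\lesssim1$. By Theorem \ref{thm-main}(i), $H=c(1+\eta_t*\mu)$ has a fill-in, for a constant $c>0$ independent of $\mu$ and $t$. Letting $t\to0$ gives $\mathfrak m(E)\gtrsim\mu(E)$.
\end{proof}

\begin{remark}
If $E$ has finite length, David's theorem \cite{David} shows that $\mathfrak m(E)=0$ exactly when $E$ is purely unrectifiable. So the mean curvature of fill-ins can concentrate on any rectifiable arc, but not on the four-corner Cantor set.

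More precisely, let $\mu_N$ be normalized area on the $N$-th generation of that set, and let $H_N=1+\eta_{4^{-N}}*\mu_N$. Each generation contributes a fixed amount of curvature, so (B) gives $\cn{H_N}\approx\sqrt N$. Hence $\lambda_0(\gamma,H_N)\approx N^{-1/2}$, although $\int_{B(x,r)}H_N\lesssim r$ for all $x$, $r$ and $N$. No bound of the form $\int_{B(x,r)}H\le cr$ can therefore guarantee a fill-in.
\end{remark}

\end{document}
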